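\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\def\R{\mathbb R}
\def\T{\mathbb T}
\def\N{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{{\rm id}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newenvironment{pf}{\noindent{\bf Proof\,:}}{\hfill$\Box$\bigskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Unbounded growth of moments for smooth periodic solutions
of the 3D relativistic Vlasov-Maxwell system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We construct global $C^\infty$ solutions of the relativistic Vlasov-Maxwell
system on $\T^3$, with arbitrarily small and compactly supported data,
whose high momentum moments grow like a power of $t$. The largest momentum
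grows like $t^{2/3}$ and the particle distribution acquires a power-law tail,
although the fields and the energy density stay small for all time.
\end{abstract}


\section{Introduction and main result}

A collisionless plasma is a gas of charged particles that interact only
through their common electromagnetic field. We consider one species in the
periodic box $\T^3=(\R/2\pi\mathbb Z)^3$, neutralized by a fixed uniform
background. With mass, charge and speed of light equal to one, a particle
of momentum $p\in\R^3$ has energy $\gamma=\sqrt{1+|p|^2}$ and velocity
$v=p/\gamma$, and it moves according to
\[ \dot x=v,\qquad \dot p=E+v\wedge B. \]
The phase space density $f(t,x,p)\ge0$ therefore obeys the Vlasov equation
\begin{equation}\label{vlasov}
  \partial_tf+v\cdot\nabla_xf+(E+v\wedge B)\cdot\nabla_pf=0.
\end{equation}
The fields are governed by Maxwell's equations
\begin{equation}\label{maxwell}
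  \partial_tE=\nabla\wedge B-j,\quad \partial_tB=-\nabla\wedge E,\quad
  \nabla\cdot E=\rho-\bar\rho,\quad\nabla\cdot B=0,
\end{equation}
where $\rho=\int f\,dp$, $j=\int vf\,dp$, and $\bar\rho$ is the spatial mean
of $\rho$. The presence of fast particles is measured by
\[ P_\infty(t)=\sup\{|p|: f(t',x,p)\ne0\mbox{ for some }x\mbox{ and }t'\le t\},
   \qquad {\cal I}_\theta(t,x)=\int_{\R^3}\gamma^\theta f\,dp. \]
Conservation of energy controls the integral of ${\cal I}_1$, but not that
of any higher moment.
\medskip

These quantities are at the center of the existence theory. For the system
on $\R^3$ without background the situation is as follows.

\begin{theorem}[Glassey/Strauss, Kunze, OpenAI]\label{known}
Let $0\le f^{(0)}\in C_0^\infty(\R^6)$ and
$E^{(0)},B^{(0)}\in C_b^\infty\cap L^2$ satisfy the divergence constraints.
\begin{itemize}
\item[(a)] The classical solution can be continued as long as $P_\infty$ is bounded.
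\item[(b)] It can be continued as long as
$\sigma_{-1}=\max_{|\omega|=1}\int\gamma^{-1}(1+v\cdot\omega)^{-1}f\,dp$
is bounded in $L^2_x$.
\item[(c)] It exists for all $t\ge0$.
\end{itemize}
\end{theorem}
Part (a) is from \cite{GS86} and (b) is from \cite{Kunze}. Criteria in terms
of ${\cal I}_\theta$ are given in \cite{Kunze,LS,Patel}. Part (c) is the recent
result \cite{OpenAI}.

The momentum bound behind (c) depends on the time interval. It leaves open
whether a plasma of finite energy can accelerate its particles without limit
as $t\to\infty$. In $\R^3$ dispersion prevents this for small localized data
\cite{GS87,Big}, and for the repulsive Vlasov-Poisson system it does so for
all data in $C^1_0$ \cite{Wang}. On the torus there is no such decay, and
already for the Vlasov-Poisson system the upper bounds grow with time
\cite{BR,Pallard}. In the other direction, densities and fields can become
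large at a given finite time \cite{BCP}. We know of no earlier example of a
smooth finite-energy solution with an unbounded moment. The question is a
kinetic counterpart of Bourgain's problem on the growth of Sobolev norms
\cite{Bourgain}.
\medskip

We show that unbounded growth occurs on $\T^3$. For $a,\beta>0$ and
$\xi=x_1-t$ consider the vacuum wave
\[ E_\ast=(0,-a\sin\xi,a\cos\xi),\qquad B_\ast=(\beta,-a\cos\xi,-a\sin\xi). \]
The constant component $\beta$ is part of the initial magnetic field.
No external force is applied.

\begin{theorem}\label{main}
Let $a,\beta>0$ and $\kappa\in\N+\frac12$, $\kappa>5000$. There is
$0\le f_\ast\in C_0^\infty(\T^3\times\R^3)$ with the following property.
For every sufficiently small $\eps>0$ there is a family of global $C^\infty$
solutions of (\ref{vlasov}), (\ref{maxwell}), indexed by small $\eta>0$, whose
initial data converge in $C^\infty$ to $(\eps f_\ast,E_\ast(0),B_\ast(0))$ as
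$\eta\to0$. The initial densities are supported in a common compact set,
and each solution behaves as follows for $t\to\infty$.
\begin{itemize}
\item[(a)] ${\cal I}_\theta$ does not depend on $x$. It is bounded if
$\theta<\kappa$, and if $\theta>\kappa$ there is $c_\theta>0$ such that
\[ {\cal I}_\theta(t)\sim c_\theta\,t^{\frac23(\theta-\kappa)}. \]
\item[(b)] $P_\infty(t)\sim(\frac92\beta a^2)^{1/3}\,t^{2/3}$.
\item[(c)] $E-E_\ast$ and $B-B_\ast$ tend to zero uniformly in $x$.
Moreover, $f(t,x+te_1,\cdot)$ converges weakly, as a measure, to a density
$f_\infty(x,\cdot)$ with
\[ \int_{|p|>R}f_\infty(x,p)\,dp\asymp R^{-\kappa},\qquad R\to\infty. \]
\end{itemize}
\end{theorem}

These solutions are {\em helical}: they are invariant under a translation
in $x_1$ combined with a rotation about the $x_1$-axis, see (\ref{ans1}) and
(\ref{ans2}). As a consequence of the theorem, the continuation criteria have
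no analogue on the torus that is uniform in time.

\begin{cor}\label{maincor}
\begin{itemize}
\item[(a)] For all $k\in\N$ and $\eps_0>0$ there is a global $C^\infty$ solution,
with compactly supported data of $C^k$ norm at most $\eps_0$, such that
$\sigma_{-1}+\rho+{\cal I}_1+|E|+|B|\le\eps_0$ for all $(t,x)$, whereas
$P_\infty$ and all sufficiently high moments tend to infinity.
\item[(b)] Every global helical solution with $\beta>0$ and compactly supported
data satisfies $P_\infty(t)\le C(1+t)^{2/3}$. Thus the rate in
Theorem \ref{main}(b) is the largest possible in this class.
\end{itemize}
\end{cor}

Our data are special, and nothing is claimed about generic data or about
the problem in $\R^3$. The number $5000$ has not been optimized.

The mechanism is cyclotron autoresonance, which was discovered for test
particles in \cite{KL,Dav}. In the field $(E_\ast,B_\ast)$ a particle with
$\gamma-p_1=\beta$ stays in phase with the wave forever. This requires the phase
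velocity to be exactly one \cite{RB}. A plasma changes the phase velocity,
and the accelerated particles also drain the wave, so the difficulty is to
maintain the resonance self-consistently. Exact circularly polarized plasma
waves are classical \cite{LuSu}, but being steady they show no growth.

We prescribe the particles at $t=\infty$ and solve backwards, an idea due to
Caglioti and Maffei \cite{CM} and developed in \cite{HV,IPWW,BCGIR}. In those
works the field decays at a (stretched) exponential rate, which controls the
plasma echoes \cite{MV}. Here the power-law tail produces a current that decays
only like a power of $t$. We use that this current is Gevrey regular with
respect to $t\partial_t$. Repeated corrections, in the spirit of Neishtadt's
averaging theorem \cite{Nei}, then give an approximate solution whose error is
small enough to beat the echoes. The data are smooth because $f^{(0)}$ is made
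to vanish to the even order $2\kappa-1$ on the hypersurface of resonant particles.
This hypersurface is found together with the field.
\medskip

Section \ref{prel} contains the helical reduction and the analysis of the
orbits in the vacuum wave. In Section \ref{current} we estimate how the current
responds to a change of the field. Theorem \ref{main} is proved in
Section \ref{mainproof} and Corollary \ref{maincor} in Section \ref{corproof}.
None of the results quoted above is used in the proofs. In the construction,
constants $C,c>0$ do not depend on $t$, $\eta$, the starting time $T$, or the
radii $r,r'$ introduced below.


\section{Some preliminaries}
\label{prel}

Transverse vectors are written as complex numbers, $p_\perp=p_2+ip_3$.
Given $u=u(t)\in\R^3$, put $b=a+u_1+iu_2$ and
\begin{equation}\label{ans1}
  E_1=-u_3',\quad E_\perp=(ib-b')e^{i\xi},\quad
  B_1=\beta,\quad B_\perp=-be^{i\xi}.
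\end{equation}
Thus $u=0$ gives the vacuum wave. We look for $f$ in the form
\begin{equation}\label{ans2}
  f(t,x,p)=F(t,z,\ell),\qquad z=p_\perp e^{-i\xi}+b,\qquad
  \ell=p_1+u_3-\frac{|z|^2}{2\beta}.
\end{equation}
The change of variables $p\mapsto(z,\ell)$ preserves volume. Define
\begin{gather*}
  H(z,\ell,u)=\gamma-\ell-\frac{|z|^2}{2\beta},\qquad
  \gamma^2=1+|z-b|^2+\Big(\ell-u_3+\frac{|z|^2}{2\beta}\Big)^2,\\
  J=\nabla_uH=-\gamma^{-1}\big(\re(z-b),\im(z-b),p_1\big),\\
  L(\partial_t)u=(u_1''+2u_2',\,u_2''-2u_1',\,u_3'').
\end{gather*}
Note that $\det L(\lambda)=\lambda^4(\lambda^2+4)$.

\begin{lemma}\label{reduction}
The functions (\ref{ans1}), (\ref{ans2}) solve (\ref{vlasov}), (\ref{maxwell})
if and only if $F$ is constant along the solutions of the Hamiltonian system
\begin{equation}\label{ham}
  \dot z=-2i\beta\,\partial_{\bar z}H
  =\frac i\gamma\big((\gamma-p_1-\beta)z+\beta b\big),\qquad\dot\ell=0,
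\end{equation}
and
\begin{equation}\label{field}
  Lu+\int J(z,\ell,u)\,F\,dz\,d\ell=0.
\end{equation}
\end{lemma}
\begin{pf}
We have $E=-\partial_tA$ and $B=\beta e_1+\nabla\wedge A$ with $A_1=u_3$ and
$A_\perp=be^{i\xi}$. Along a characteristic,
$\frac d{dt}(p_\perp+A_\perp)=-i\beta v_\perp$ and $\dot\xi=v_1-1$, which gives
the equation for $z$. The derivatives of $p_1+u_3$ and of $|z|^2/(2\beta)$ both
equal $-\im(\bar zb)/\gamma$, so $\dot\ell=0$. The density $\rho=\int F$ is
constant, and $E$ and $B$ are divergence free. What remains of (\ref{maxwell})
is $(\partial_t^2-\Delta)A=j$, that is,
\[ b''-2ib'=\int\frac{z-b}\gamma\,F\,dz\,d\ell,\qquad
   u_3''=\int\frac{p_1}\gamma\,F\,dz\,d\ell. \]
This is (\ref{field}).
\end{pf}

Now let $u=0$. Then $w=H=\gamma-p_1>0$ is conserved, and we call
$\delta=w-\beta$ the detuning. In the proper time $\sigma$, $d\sigma=dt/\gamma$,
equation (\ref{ham}) reads $dz/d\sigma=i(\delta z+\beta a)$. Consider the orbit
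starting at a real point $z_0$ with energy $\gamma_0$, and put
$\mu=a(\beta a+\delta z_0)$. With $\tau$ denoting the elapsed time,
\begin{equation}\label{orbit}
\begin{gathered}
  z=z_0+\frac\mu a\,\frac{e^{i\delta\sigma}-1}\delta,\qquad
  \gamma=\gamma_0+\mu\,\frac{1-\cos\delta\sigma}{\delta^2},\\
  \tau=\gamma_0\sigma+\mu\,\frac{\delta\sigma-\sin\delta\sigma}{\delta^3}.
\end{gathered}
\end{equation}
These formulas extend to $\delta=0$, where the orbit is unbounded.
For $\delta\ne0$ the orbit is a circle about $-\beta a/\delta$ with period
\[ \Pi=2\pi(\mu+\gamma_0\delta^2)\,|\delta|^{-3}. \]
The time average of a function $\varphi$ over such an orbit is written
$\langle\varphi\rangle$.

A {\em cell} is a small closed rectangle in the $(\delta,\ell)$-plane, together
with a real-valued function $z_0$, analytic near the rectangle, such that
$H(z_0,\ell,0)=\beta+\delta$. It is {\em regular} if $\delta\ne0$ and
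$\partial_\delta\Pi\ne0$ on it. We also fix one {\em resonant} cell, centered at
$(0,\ell_\ast)$ with $\ell_\ast=(1+a^2-\beta^2)/(2\beta)$ and
$z_0(0,\ell_\ast)=0$. It exists because $\partial H/\partial\re z=-a/\gamma$ at
$z=0$. We take it so small that $\mu\asymp1$ and that
${\rm sgn}(\delta)\Pi^{-1/3}$ can replace $\delta$ as an analytic coordinate.

On a cell, (\ref{orbit}) defines $z(\tau,\delta,\ell)$ for all $\tau\in\R$.
Since $\tau$ and $\delta$ are time and energy for $H(\cdot,\ell,0)$, the map
$(\tau,\delta)\mapsto z$ is a local diffeomorphism with constant Jacobian.
We use the same coordinates when $u\ne0$. Then (\ref{ham}) becomes
\begin{equation}\label{canon}
  \dot\tau=\partial_\delta H,\qquad\dot\delta=-\partial_\tau H,
  \qquad\mbox{with}\quad H|_{u=0}=\beta+\delta.
\end{equation}
If the argument $u$ of $J$ is omitted, then $u=0$.

\begin{lemma}\label{three}
On every closed orbit $\langle J_2\rangle=0$. There are three regular cells
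such that the values of $(\langle J_1\rangle,\langle J_3\rangle)$ at their
centers contain $0\in\R^2$ in the interior of their convex hull.
\end{lemma}
\begin{pf}
The closed orbits are parametrized by $w>0$, $w\ne\beta$, and their radius $R>0$.
Since $\gamma=(1+w^2+|z-a|^2)/(2w)$, averaging gives
\[ \langle J\rangle=\Big(\frac{am}\delta,\,0,\,m-1\Big),\qquad
   m=\frac{2w^2}{1+w^2+R^2+a^2w^2/\delta^2}. \]
For large $R$ we get one vector in each of the two open lower quadrants,
according to the sign of $\delta$. For fixed $R$ and $w\to\infty$ the vector
tends to $(0,1)$. This gives three orbits with the required property, which is
stable under perturbation. Next, $\ell=\gamma-w-|z|^2/(2\beta)$ is an affine
function of $R^2$ with slope $\frac1{2w}-\frac1{2\beta}\ne0$. Hence $(\delta,\ell)$
are analytic coordinates on the two connected families $\pm\delta>0$, and we may
take $z_0=R-\beta a/\delta$. The resonant cell shows that the analytic function
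$\partial_\delta\Pi$ does not vanish identically on either family. So it is
nonzero on a dense set.
\end{pf}

From now on only these three cells and the resonant one are used. The next
lemma says that time and period may be dilated simultaneously by a complex factor,
uniformly up to the resonance.

\begin{lemma}\label{analytic}
There is $c_0>0$ with the following property. Let $\tau\in\R$ and let
$(\delta,\ell)$ lie in a cell. For $(\lambda,\ell')$ near $(1,\ell)$ define
$\delta'$ near $\delta$ by $\Pi(\delta',\ell')=\lambda\Pi(\delta,\ell)$, with
$\delta'=0$ if $\delta=0$. Then
\[ (\lambda,\ell',y_1,y_2,u)\mapsto J(\lambda\tau+y_1,\delta'+y_2,\ell',u) \]
extends holomorphically, with a uniform bound, to
\[ |\lambda-1|,\ |\ell'-\ell|,\ |y_1|,\ |u|<c_0,\qquad |y_2|<c_0(1+|\tau|)^{-2}. \]
The same holds for $\gamma$, divided by its value at the center.
\end{lemma}
\begin{pf}
Consider the resonant cell. Write $\tau=m\Pi+\tau_\ast$ with $m\in\mathbb Z$ and
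$|\tau_\ast|\le\Pi/2$; if $\delta=0$, take $m=0$ and $\tau_\ast=\tau$. Let
$\sigma_\ast$ be the proper time belonging to $\tau_\ast$ and
$\varrho=1+|\sigma_\ast|$. Then $|\delta\sigma_\ast|\le\pi$, so (\ref{orbit}) gives
\begin{equation}\label{sizes}
  \gamma\asymp\varrho^2,\qquad 1+|\tau_\ast|\asymp\varrho^3,\qquad
  |\delta|\varrho\le C.
\end{equation}
Use the variables $\sigma/\varrho$, $\delta\varrho$, $\ell$. By (\ref{orbit}),
the functions $\tau/\varrho^3$ and $(\re z,\im z,p_1)/\varrho^2$ are holomorphic
and uniformly bounded on a complex neighborhood of fixed size of the given point.
At that point the derivative of $\tau/\varrho^3$ with respect to $\sigma/\varrho$
is $\gamma/\varrho^2\asymp1$. By the implicit function theorem,
$(\re z,\im z,p_1)$ is holomorphic in $(\tau,\delta,\ell)$ on the polydisc with
radii $(c\varrho^3,c/\varrho,c)$ about $(\tau_\ast,\delta,\ell)$. For small $c$ it
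varies there by less than $\gamma/10$. For small $u$, the number $\gamma^2$ then
changes by less than half its size, so $J$ and the normalized $\gamma$ are
holomorphic and bounded.

It remains to see that our arguments lie in this polydisc once $m$ periods are
subtracted. We have $|\delta'+y_2-\delta|\le Cc_0/\varrho$, and the reduced time is
\[ \lambda\tau_\ast+y_1-m\big[\Pi(\delta'+y_2,\ell')-\Pi(\delta',\ell')\big]. \]
If $m\ne0$, then $|m|\Pi\le2|\tau|$ and $|\delta|\ge c|\tau|^{-1/3}$. Hence the
last term is at most $C|\tau||y_2|/|\delta|\le Cc_0$, and the reduced time is
within $Cc_0\varrho^3$ of $\tau_\ast$. On a regular cell the first step holds
with $\varrho=1$ by compactness, and the second is unchanged.
\end{pf}

In particular, the derivatives of $J$ of order $k$ in $(\tau,\delta,\ell,u)$
are $O((1+|\tau|)^{2k})$.

A {\em label} is a point $\zeta=(s,\delta,\ell)$ with $|s|\le s_0$ and
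$(\delta,\ell)$ in the disjoint union of the four cells. It stands for the
trajectory $\tau=t+s$. The number $s_0\ge2$ is fixed in Section \ref{mainproof}.
Let $D=\Pi\partial_\Pi$ at fixed $(s,\ell)$, with $D=0$ on $\{\delta=0\}$.
For functions of $(t,\zeta)$ define the pointwise Gevrey norms
\[ Z=t\partial_t+D,\qquad
   |\varphi|_r=\sum_{k\ge0}\frac{r^k}{k!^2}\,|Z^k\varphi|. \]
The radii satisfy $r_0/2\le r'<r\le r_0$, where $r_0\le1$ is so small that the
finitely many cutoff functions chosen below have bounded norm. All of these are
taken in the Gevrey class of order two. One of them is a nondecreasing $\chi$
with $\chi=0$ on $]-\infty,1]$ and $\chi=1$ on $[2,\infty[$. Where stated we also
allow $r=0$, meaning that $|\varphi|_0=|\varphi|$ and $\varphi$ is merely continuous.
For functions of $t\ge T$ put $\|h\|_{m,r}=\sup_tt^m|h|_r$.

A {\em profile} is a function $g(\zeta)$, compactly supported in the interior
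of the label set, such that
\[ \|g\|_r=\sup_{\delta\ne0}\,\Pi^N|g|_r<\infty,\qquad N=3000. \]
We shall use the inequalities
\begin{equation}\label{rules}
\begin{gathered}
  |\varphi_1\varphi_2|_r\le|\varphi_1|_r|\varphi_2|_r,\qquad
  |Z\varphi|_{r'}\le C(r-r')^{-2}|\varphi|_r,\\
  \Big|\int_t^\infty\varphi\,dt'\Big|_r\le C\int_t^\infty|\varphi|_r\,dt',\qquad
  \Big|\int\varphi g\,d\zeta\Big|_r\le C\|g\|_r\sup_\zeta\Pi^{1-N}|\varphi|_r.
\end{gathered}
\end{equation}
The first two follow from the definition, and the third from the substitution
$t'=\lambda t$. For the last, write
$g\,d\zeta=\hat g\,\Pi^{-1}d\Pi\,ds\,d\ell$ with
$\hat g=g\,\Pi/|\partial_\delta\Pi|$, treating the two halves of the resonant cell
separately. Then $|\hat g|_r\le C|g|_r$, and $\Pi^{-1}d\Pi$ is dilation invariant.
Furthermore, if $\varphi(\lambda t,\lambda\Pi)$ is holomorphic and bounded by
$A$ for $|\lambda-1|<c$, then $|\varphi|_r\le CA$ by Cauchy's estimates.

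An {\em observable of order $q$} is a function $\varphi(\tau,\delta,\ell)$,
$\delta\ne0$, that is $\Pi$-periodic in $\tau$ and has the following property.
As a function of $\vartheta=\tau/\Pi$ and $\Pi$, it is holomorphic and bounded
by $C\Pi^q$ on the polydisc with radii $(c/\Pi,c\Pi)$ about each real point.
By Lemma \ref{analytic}, $J$ and $\nabla_uJ$ have order $0$. The operator
$\Pi\partial_\Pi$, taken at fixed $\vartheta$, preserves the order, and
$\partial_\vartheta$ raises it by one. Also $|\varphi(t+s)|_r\le C\Pi^q$.
For the bracket $\{\varphi_1,\varphi_2\}=\partial_\tau\varphi_1
\partial_\delta\varphi_2-\partial_\delta\varphi_1\partial_\tau\varphi_2$ and a
time lag $\nu\ge0$, the chain rule gives
\begin{equation}\label{bracket}
  \{\varphi_1,\varphi_2(\cdot+\nu)\}=\frac{\partial_\delta\Pi}{\Pi^2}
  \Big[\partial_\vartheta\varphi_1\Big(\Pi\partial_\Pi\varphi_2
  -\frac\nu\Pi\,\partial_\vartheta\varphi_2\Big)
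  -\Pi\partial_\Pi\varphi_1\,\partial_\vartheta\varphi_2\Big].
\end{equation}
Here $\varphi_1$ is evaluated at $\vartheta$ and $\varphi_2$ at
$\vartheta+\nu/\Pi$, and the prefactor has order $0$. Thus the bracket of
observables of orders $q_1,q_2$ has order $q_1+q_2+1$. The bracket of two
vectors is the matrix of the brackets of their components.

\begin{lemma}\label{mixing}
Let $\varphi$ be an observable of order $q$, let $q+k\le N-1$ and $t\ge2s_0$. Then
\[ \Big|\int\big(\varphi(t+s)-\langle\varphi\rangle\big)\,g\,d\zeta\Big|_{r'}
   \le C(r-r')^{-2k}\,t^{-k}\,\|g\|_r. \]
The absolute value of the integral is at most
$Ct^{-k}\|g\|_r\max_{i\le k}\sup\Pi^{-q}|(\Pi\partial_\Pi)^i\varphi|$, with $C$
independent of $\varphi$. Both bounds also hold with $\varphi(t)$ in place of
$\varphi(t+s)$.
\end{lemma}
\begin{pf}
Let $\varphi_1$ be the primitive of $\varphi-\langle\varphi\rangle$ in $\vartheta$
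with mean zero. At $\vartheta=(t+s)/\Pi$ we have
$D[\varphi_1]=\Pi\partial_\Pi\varphi_1-\vartheta(\varphi-\langle\varphi\rangle)$.
Integration by parts yields
\[ \int(\varphi-\langle\varphi\rangle)\,\hat g\,\frac{d\Pi}\Pi
   =\frac1{t+s}\int\Pi\big[(\Pi\partial_\Pi\varphi_1+\varphi_1)\,\hat g
   +\varphi_1D\hat g\big]\,\frac{d\Pi}\Pi. \]
The new observables have mean zero and order $q+1$. Repeat this $k$ times and
use (\ref{rules}).
\end{pf}


\section{Bounds on the current}
\label{current}

In the variables $(\tau-t,\delta,\ell)$, the system (\ref{canon}) has the vector field
\[ X(t,\zeta,u)=(\partial_\delta H-1,\,-\partial_\tau H,\,0)(t+s,\delta,\ell,u). \]
The trajectory that tends to the label $\zeta$ is $\zeta+y(t,\zeta)$, where
$y=(y_1,y_2,0)$ solves
\begin{equation}\label{yeq}
  y(t,\zeta)=-\int_t^\infty X(t',\zeta+y(t',\zeta),u(t'))\,dt'.
\end{equation}
If the labels are distributed according to $g$, then the integral in
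(\ref{field}) is
\[ S[u,g](t)=\int J(t+s+y_1,\delta+y_2,\ell,u(t))\,g\,d\zeta. \]
Its linearization at $u=0$ is
\begin{equation}\label{Lambda}
  \Lambda_gh(t)=\int\Big[\nabla_uJ(t+s)\,h(t)
  -\int_t^\infty\{J(t+s),J(t'+s)\}\,h(t')\,dt'\Big]\,g\,d\zeta.
\end{equation}
In what follows $T_0\ge2s_0$ is a fixed, sufficiently large number.

\begin{lemma}\label{char}
Let $T\ge T_0$ and $\|u\|_{21,r},\|\tilde u\|_{21,r}\le2$ on $[T,\infty[$, where
$r=0$ is allowed. Then (\ref{yeq}) has a unique solution with $|y|\le t^{-10}$.
Let $\tilde y$ be the solution for $\tilde u$, and put $h=u-\tilde u$ and
$[h](t)=\int_t^\infty t'^2|h|_r\,dt'$.
\begin{itemize}
\item[(a)] $|y|_r\le Ct^{-18}$ and $|y-\tilde y|_r\le C[h]$. At fixed $\Pi$, and
also at $\delta=0$, the function $y$ is holomorphic in $(s,\ell)$ on complex
neighborhoods of a fixed size, with the same bounds.
\item[(b)] $\id+y(t,\cdot)$ is a volume preserving $C^1$ diffeomorphism onto its image.
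\item[(c)] In the resonant cell, $|y(t,\zeta)-y(t,s,0,\ell)|_r\le C|\delta|t^{-16}$.
\item[(d)] $|S[u,g]-S[\tilde u,g]-\Lambda_gh|_r\le Ct^{-14}\|g\|_r\,(|h|_r+[h])$.
\end{itemize}
\end{lemma}
\begin{pf}
We have $H-\beta-\delta=u\cdot\int_0^1J(\cdot,\theta u)\,d\theta$. Apply
Lemma \ref{analytic} with $\tau=t+s$, writing
$\lambda t+s=\lambda\tau+(1-\lambda)s$. It shows that $J$ and $t^{-2}X$, evaluated
at $(\zeta+y,u)$, are power series in $(t^2y,u)$ whose coefficients of degree
$k$ have norm $|\cdot|_r\le C^{k+1}$. Moreover $X=0$ for $u=0$. Since $|\cdot|_r$
is submultiplicative, functions with $|y|_r\le t^{-10}$ may be substituted, and
\[ |X|_r\le Ct^2|u|_r,\qquad|\nabla_yX|_r\le Ct^4|u|_r,\qquad
   |\nabla_uX|_r\le Ct^2. \]
Hence (\ref{yeq}) is a contraction on this set if $T_0$ is large, also for
complex $(s,\ell)$. This proves existence, uniqueness and (a).

The first and second $\zeta$-derivatives of $X$ are $O(t^{-17})$ and $O(t^{-15})$.
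So $y$ is $C^1$ in $\zeta$ with $\nabla_\zeta y=O(t^{-16})$. The Jacobian of
$\id+y$ is constant in time by Liouville's theorem and tends to one, which gives (b).

For (c), compare the series of $X$ at $\zeta$ and at $(s,0,\ell)$. Their difference
gains a factor $Ct^2|\delta|$. This is trivial if $|\delta|\ge ct^{-2}$, and
otherwise it follows from Cauchy's estimate in $y_2$ at $\delta=0$. The two
integral equations thus differ by a term of norm at most
$C|\delta|\int_t^\infty t'^4|u|_r\,dt'$.

Finally let $y^{\rm lin}=-\int_t^\infty\nabla_uX(t',\zeta,0)h\,dt'$. Since
$t^2|y|_r+|u|_r\le Ct^{-16}$, Taylor's formula gives
$|y-\tilde y-y^{\rm lin}|_r\le Ct^{-16}[h]$. Therefore the integrands of $S[u,g]$
and $S[\tilde u,g]$ differ by $\nabla_uJ\,h+\nabla_yJ\,y^{\rm lin}$, up to an error
of norm $Ct^{-14}(|h|_r+[h])$. This is (d).
\end{pf}

We approximate $\Lambda_g$ in two ways. On slowly varying functions it is close
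to a differential operator. Let $J^{[0]}=J-\langle J\rangle$, and let $J^{[k+1]}$
be the primitive of $J^{[k]}$ in $\tau$ with mean zero. Then $J^{[k]}$ has order $k$.
Define the matrices
\begin{gather*}
  M_0(g)=\int\big\langle\nabla_uJ+\{J,J^{[1]}\}\big\rangle\,g\,d\zeta,\\
  M_k(g)=(-1)^k\int\big\langle\{J,J^{[k+1]}\}\big\rangle\,g\,d\zeta,
  \qquad1\le k\le6.
\end{gather*}

\begin{lemma}\label{slow}
On $[T_0,\infty[$,
\[ \Big\|\Lambda_gh-\sum_{k=0}^6M_k(g)\,h^{(k)}\Big\|_{26,r'}
   \le C(r-r')^{-24}\,\|g\|_r\,\|h\|_{21,r}. \]
\end{lemma}
\begin{pf}
Seven integrations by parts give
\begin{align*}
  -\int_t^\infty J(t'+s)\cdot h\,dt'
  ={}&-\langle J\rangle\cdot\int_t^\infty h\,dt'
  +\sum_{k=0}^6(-1)^kJ^{[k+1]}(t+s)\cdot h^{(k)}(t)\\
  &+\int_t^\infty J^{[7]}(t'+s)\cdot h^{(7)}\,dt'.
\end{align*}
Insert this in (\ref{Lambda}). The coefficients of $\int_t^\infty h$ and of
$h^{(k)}(t)$ are integrals against $g$ of observables of order at most $8$.
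By Lemma \ref{mixing} we may replace these by their means, with errors
$C(r-r')^{-12}t^{-6}\|g\|_r$. The mean of
$\{J,\langle J\rangle\}=\partial_\tau J\otimes\partial_\delta\langle J\rangle$
is zero, and the other means give the $M_k(g)$. These errors are admissible, since
\[ \Big|\int_t^\infty h\Big|_r\le Ct^{-20}\|h\|_{21,r},\qquad
   |h^{(k)}|_{r'}\le C(r-r')^{-2k}\,t^{-21-k}\|h\|_{21,r}. \]
In the last term, (\ref{bracket}) shows that $\{J(t+s),J^{[7]}(t'+s)\}$ is
holomorphic and bounded by $C\Pi^8t'$ under a simultaneous complex dilation of
$t,t',\Pi$. Its contribution is therefore at most
$C\|g\|_r\int_t^\infty t'|h^{(7)}|_{r'}\,dt'$, which is of order $t^{-26}$.
\end{pf}

On rapidly decreasing functions $\Lambda_g$ is close to a convolution.
Put $Q_\nu=\{J,J(\cdot+\nu)\}$, $K(\nu)=-\int\langle Q_\nu\rangle g\,d\zeta$, and
\[ \bar\Lambda_gh(t)=\Big(\int\langle\nabla_uJ\rangle\,g\,d\zeta\Big)h(t)
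   +\int_0^\infty K(\nu)\,h(t+\nu)\,d\nu. \]
For continuous functions on $[T,\infty[$ let
\[ \|h\|_\sharp=\sup_{t\ge T}e^{t^\alpha}|h(t)|,\qquad\alpha=\frac1{120}. \]

\begin{lemma}\label{fast}
We have $|K(\nu)|\le C\|g\|_r(1+\nu)^{-9}$ and
\[ \|t^9(\Lambda_g-\bar\Lambda_g)h\|_\sharp\le C\|g\|_r\,\|h\|_\sharp. \]
\end{lemma}
\begin{pf}
Averaging (\ref{bracket}) over $\vartheta$ gives
$\langle Q_\nu\rangle=A_1(\nu)+\nu A_2(\nu)$, where $A_1,A_2$ are observables of
order $1$. They have mean zero, because every product in (\ref{bracket}) contains
a $\vartheta$-derivative. The bound on $K$ follows from Lemma \ref{mixing} with $k=10$.

Let $\|g\|_r=1$. The local terms of $\Lambda_g$ and $\bar\Lambda_g$ differ by
$O(t^{-9})$, again by Lemma \ref{mixing}. By (\ref{bracket}) and Cauchy's estimates,
$|(\Pi\partial_\Pi)^iQ_\nu|\le C\Pi(1+\nu)^{i+1}$. Hence the difference of the
kernels satisfies
\[ \Big|\int\big(Q_\nu(t+s)-\langle Q_\nu\rangle\big)\,g\,d\zeta\Big|
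   \le Ct^{-k}(1+\nu)^{k+1},\qquad0\le k\le N-2. \]
For $\nu\le t^{1-\alpha/2}$ take $k=22/\alpha=2640$. The integral of the right side
over this range is at most $Ct^{2-k\alpha/2}=Ct^{-9}$. For larger $\nu$, which is
where the echoes lie, take $k=0$ and use
\[ \int_{t^{1-\alpha/2}}^\infty(1+\nu)\,e^{-(t+\nu)^\alpha}d\nu
   \le Ct^2e^{-t^\alpha-ct^{\alpha/2}}. \]
\end{pf}

The convolution equation can be solved without any stability assumption.

\begin{lemma}\label{inverse}
If $\|g\|_r$ is sufficiently small and $T\ge T_0$ is an integer, then there is a
linear operator $\Gamma$ such that $\Gamma e\in C^2$,
$(L+\bar\Lambda_g)\Gamma e=e$ on $[T,\infty[$, and
$\|\Gamma e\|_\sharp\le C\|t^8e\|_\sharp$. Here $C$ is independent of $g$ and $T$.
\end{lemma}
\begin{pf}
For $\re\lambda>0$, the operator $L+\bar\Lambda_g$ multiplies $e^{-\lambda t}$ by a
holomorphic matrix ${\cal M}(\lambda)$. By Lemma \ref{fast},
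${\cal M}(\lambda)-L(-\lambda)$ and its first six derivatives are $O(\|g\|_r)$.
The matrix $L(-\lambda)$ is normal, with eigenvalues $\lambda^2$ and
$\lambda^2\pm2i\lambda$. Hence $|{\cal M}^{-1}|\le C|\lambda|^{-2}$ for
$|\lambda|\ge3$. On the half disc $|\lambda|\le3$, the determinant
$d=\det{\cal M}$ satisfies $\re d^{(6)}\ge6!/2$.

Let $m\ge T$ be an integer. We claim that for some $x_m$ with
$0\le x_m-\alpha m^{\alpha-1}\le1/m$ one has $|d|\ge cm^{-6}$ on
$\{\re\lambda=x_m,\ |\lambda|\le3\}$. Otherwise there are seven points in the
half disc, at mutual distance at least $1/(6m)$, where $|d|<cm^{-6}$. The divided
difference of $d$ at these points is then at most $7\cdot6^6c$ in modulus. By the
Hermite-Genocchi formula it is an average of $d^{(6)}/6!$ over their convex hull,
so its real part is at least $1/2$. For small $c$ this is a contradiction.

Consequently
\[ \Gamma_m(t)=\frac1{2\pi i}\int_{\re\lambda=x_m}e^{-\lambda t}
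   {\cal M}(\lambda)^{-1}d\lambda \]
is a fundamental solution of $L+\bar\Lambda_g$ on $\R$, and
$|\Gamma_m(t)|\le Cm^6e^{-x_mt}$. Set
\[ \Gamma e(t)=\sum_{m\ge T}\int_m^{m+1}\Gamma_m(t-t')\,e(t')\,dt'. \]
For $t'\in[m,m+1]$ we have $0\le x_m-\alpha t'^{\alpha-1}\le2/m$. Concavity of
$t^\alpha$ then gives $t^\alpha\le t'^\alpha+x_m(t-t')+4$ for all $t\ge0$. So the
$m$-th term has norm at most $Cm^{-2}\|t^8e\|_\sharp$. The sum is a continuous
distributional solution, and the equation shows that it is $C^2$.
\end{pf}

The field perturbation will decay only polynomially, so we cannot expect
$y$ to be smooth across $\delta=0$. To obtain smooth data we adapt the profile
to the field. Let $n=2\kappa-1$, an even integer with $n\ge10^4$.

\begin{lemma}\label{tail}
Suppose that $\|u\|_{21,r}\le1$ on $[T_0,\infty[$ and that $u$ vanishes to infinite
order at $T_0$. Put $Y=y(T_0,\cdot)$. There is a profile $g_1[u]\ge0$ in the
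resonant cell such that:
\begin{itemize}
\item[(a)] $\|g_1[u]\|_r\le C$ and
$\|g_1[u]-g_1[\tilde u]\|_r\le C\|u-\tilde u\|_{21,r}$.
\item[(b)] $g_1[u]\circ(\id+Y)^{-1}$ is $C^\infty$, with bounds independent of $u$.
\item[(c)] $\delta^{-n}g_1[u]$ extends continuously to $\delta=0$ and does not vanish
identically there.
\end{itemize}
Moreover, $Y$ is $C^\infty$ on $\{\delta\ne0\}$, and on compact subsets of this set
all its derivatives are $O(\|u\|_{21,r})$.
\end{lemma}
\begin{pf}
Since $u$ is flat at $T_0$, we have $Z^ky(T_0,\cdot)=D^kY$. So Lemma \ref{char}(a)
bounds $|Y|_r$, also for complex $(s,\ell)$, and the last assertion follows.

The function $Y^0(s,\ell)=Y(s,0,\ell)$ is holomorphic and $O(T_0^{-18})$. Hence
$\Theta(\zeta)=\zeta+Y^0(s,\ell)$ is an analytic diffeomorphism, which agrees with
$\id+Y$ on $\{\delta=0\}$. For $|s|\le3/2$ define $\omega=(\omega_1,\omega_2,0)$ by
$\Theta(\zeta+\omega)=\zeta+Y(\zeta)$, that is,
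\[ \omega=\big[Y(\zeta)-Y^0(s,\ell)\big]
   -\big[Y^0(s+\omega_1,\ell)-Y^0(s,\ell)\big]. \]
The second bracket is a power series in $\omega_1$ with small coefficients, on which
$D$ vanishes. Thus the equation is a contraction for $|\cdot|_r$, and
Lemma \ref{char}(a),(c) give
\[ |\omega|_r\le CT_0^{-16}|\delta|,\qquad
   |\omega-\tilde\omega|_r\le C\|u-\tilde u\|_{21,r}. \]
Fix a nonzero cutoff $\psi(s,\ell)\ge0$ with small support near $(0,\ell_\ast)$,
and a large $\Pi_0$. Set
\[ g_1[u]=(\delta+\omega_2)^n\,\psi(s+\omega_1,\ell)\,\chi(\Pi/\Pi_0). \]
Let $|\partial_s^k\psi|\le A^{k+1}k!^2$. Fa\`a di Bruno's formula and the inequality
$k!\,m_1!\cdots m_k!\le(m_1+\dots+m_k)!$ for $m_i\ge1$ give
\[ |\psi(s+\omega_1,\ell)|_r\le\sum_{k\ge0}A^{k+1}|\omega_1|_r^k\le2A. \]
The same argument applies to $\partial_s\psi$. Therefore $|g_1[u]|_r\le C|\delta|^n$
and $|g_1[u]-g_1[\tilde u]|_r\le C|\delta|^{n-1}\|u-\tilde u\|_{21,r}$. Since
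$\Pi\asymp|\delta|^{-3}$ and $n-1\ge3N$, this proves (a).

The function in (b) is the product of the smooth function
$(\delta^n\psi)\circ\Theta^{-1}$ and $\chi(\Pi/\Pi_0)\circ(\id+Y)^{-1}$. The second
factor equals one near the image of $\{\delta=0\}$ and is smooth elsewhere.
Part (c) holds because $\omega$ is $C^1$ and $|\omega|\le|\delta|/2$.
\end{pf}


\section{Proof of Theorem \ref{main}}
\label{mainproof}

{\em Step 1: The profile.} Consider the finite-dimensional linear map
\[ \Phi(g)=\Big(\int\langle J\rangle\,g\,d\zeta,\ M_0(g),\dots,M_6(g)\Big). \]
By a {\em steady bump} we mean a profile
$\psi_1(\Pi,\ell)\,[\chi(s/\Pi)-\chi(s/\Pi-1)]$, where $\psi_1\ge0$ is a cutoff
supported inside a cell, on one side of $\delta=0$ and away from it. The translates
of the bracket by multiples of $\Pi$ in $s$ sum to one. Hence a steady bump
describes a time-independent distribution $F$ when $u=0$.

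Let $V$ be the span of the $\Phi$-images of all steady bumps in the resonant cell,
and choose finitely many of them, $g^{(i)}$, whose images form a basis. We have
$\Phi(g)=\int\phi(\delta,\ell)g\,d\zeta$ with $\phi$ continuous for $\delta\ne0$.
Letting bumps concentrate shows that $\phi$ takes values in $V$ on the resonant cell.
Hence every profile $g$ in this cell satisfies
$\Phi(g)=\sum_ic_i(g)\Phi(g^{(i)})$ with bounded linear functionals $c_i$.

By Lemma \ref{three} we can add to $\sum_ig^{(i)}$ positive multiples of three steady
bumps in the regular cells, so that the sum $g_0$ satisfies
$\int\langle J\rangle g_0\,d\zeta=0$. Then $S[0,g_0]=0$. Let $f_\ast$ be the density
that (\ref{ans2}) assigns to $g_0$ for $u=0$ and $t=0$. Now $s_0$, $r_0$ and $T_0$
can be fixed. For $u$ as in Lemma \ref{tail} define
\[ g[u]=\eps g_0+\eta\Big(g_1[u]-\sum_ic_i(g_1[u])\,g^{(i)}\Big). \]
If $\eta$ is small compared to $\eps$, then
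\begin{equation}\label{gprop}
  g[u]\ge0,\qquad\|g[u]\|_r\le C\eps,\qquad\Phi(g[u])=\eps\Phi(g_0),
\end{equation}
with $C$ independent of $\eps$.

Put $M(\lambda)=L(\lambda)+\eps\sum_{k=0}^6M_k(g_0)\lambda^k$. Fix $\eps$ so small that
Lemma \ref{inverse} applies to $g[u]$ and that the coefficient of $\lambda^4$ in
$\det M$ is nonzero. Constants may now depend on $\eps$. The matrix $M^{-1}$ has
a pole of order at most four at $0$. Let $G(\lambda)$ consist of the terms of degree
$\le0$ of its Laurent series. Then $I-MG$ is a polynomial of degree at most six
without constant term. We read $\lambda$ as $\partial_t$ and $\lambda^{-1}$ as
$-\int_t^\infty$. By (\ref{rules}),
\begin{equation}\label{Gbounds}
  \|Gh\|_{21,r}\le C\|h\|_{25,r},\qquad
  \|(I-MG)h\|_{26,r'}\le C(r-r')^{-12}\|h\|_{25,r}.
\end{equation}

\medskip\noindent
{\em Step 2: An approximate solution.} For $h$ on $[T_0,\infty[$ with
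$\|h\|_{25,r}$ small, put
\[ u_h=-\chi(t/T_0)\,Gh,\qquad
   {\cal R}(h)=Lu_h+S[u_h,g[u_h]]+h\quad\mbox{for }t\ge2T_0. \]
We claim that
\begin{equation}\label{gain}
\begin{gathered}
  \|{\cal R}(0)\|_{26,r'}\le C(r_0-r')^{-52}\eta,\\
  \|{\cal R}(h)-{\cal R}(\tilde h)\|_{26,r'}
  \le C(r-r')^{-52}\|h-\tilde h\|_{25,r}.
\end{gathered}
\end{equation}
The first bound follows from $S[0,g_0]=0$, (\ref{gprop}), and Lemma \ref{mixing}
with $k=26$. For the second, abbreviate $u=u_h$, $\tilde u=u_{\tilde h}$, $g=g[u]$,
$\tilde g=g[\tilde u]$. For $t\ge2T_0$,
\begin{align*}
  {\cal R}(h)-{\cal R}(\tilde h)={}&(I-MG)(h-\tilde h)+S[\tilde u,g-\tilde g]\\
  &+\Big(S[u,g]-S[\tilde u,g]-\sum_{k=0}^6M_k(g)(u-\tilde u)^{(k)}\Big).
\end{align*}
The first term is bounded by (\ref{Gbounds}), and the last by Lemmas \ref{char}(d)
and \ref{slow}. For the middle term we use $\Phi(g-\tilde g)=0$. Lemma \ref{mixing}
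applies to $S[0,g-\tilde g]$, and Lemmas \ref{char}(d) and \ref{slow} apply to
$S[\tilde u,g-\tilde g]-S[0,g-\tilde g]$. Together they bound this term by
$C(r-r')^{-52}\|g-\tilde g\|_r$. Lemma \ref{tail}(a) completes the proof of
(\ref{gain}).

So ${\cal R}$ loses derivatives but gains a power of $t$. We exploit this by making
each correction only at late times. Let $r_m=\frac{r_0}4(3+\frac1{m+1})$ and
$t_m=A(m+1)^{104}$, where $A\ge2T_0$. Starting from $h_0=0$ and $e_0={\cal R}(0)$,
define
\[ h_{m+1}=h_m+\chi(t/t_m)\,e_m,\qquad e_{m+1}={\cal R}(h_{m+1})-{\cal R}(h_m). \]
The norm $|\chi(t/t_m)|_r$ is bounded independently of $t_m$. Hence
\begin{gather*}
  \|h_{m+1}-h_m\|_{25,r_{m+1}}\le Ct_m^{-1}\|e_m\|_{26,r_{m+1}},\\
  \|e_{m+1}\|_{26,r_{m+2}}\le C(m+1)^{104}\,t_m^{-1}\|e_m\|_{26,r_{m+1}}.
\end{gather*}
For large $A$ and small $\eta$, induction shows that the $h_m$ stay small and that
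$\|e_m\|_{26,r_{m+1}}\le C\eta2^{-m}$. Thus $h_m$ converges to
$h=\sum_m\chi(t/t_m)e_m$ at the radius $r=3r_0/4$, and ${\cal R}(h)=\sum_me_m$.
Put $u^\flat=u_h$, and from now on $g=g[u^\flat]$. Then
$\|u^\flat\|_{21,r}\le C\eta$, and for $t\ge2T_0$ the error is
\[ e=Lu^\flat+S[u^\flat,g]=\sum_m\big(1-\chi(t/t_m)\big)\,e_m. \]
Only indices with $2t_m\ge t$ contribute, so that
\begin{equation}\label{error}
  |e(t)|\le C\eta\exp(-ct^{1/104}),\qquad\mbox{and hence}\quad
  \|t^8e\|_\sharp\le C\eta.
\end{equation}

\medskip\noindent
{\em Step 3: An exact solution.} Keep $g$ fixed, and look for $u=u^\flat+u^\sharp$
on $[T,\infty[$ with $\|u^\sharp\|_\sharp\le1$. For large $T$ this implies
$|u|\le2t^{-21}$. The equation
\begin{equation}\label{solved}
  Lu+S[u,g]=0
\end{equation}
holds if $u^\sharp=-\Gamma(e+{\cal N}(u^\sharp))$, where
${\cal N}(h)=S[u^\flat+h,g]-S[u^\flat,g]-\bar\Lambda_gh$. Lemma \ref{char}(d)
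with $r=0$ and Lemma \ref{fast} give
\[ \|t^8({\cal N}(h)-{\cal N}(\tilde h))\|_\sharp\le CT^{-1}\|h-\tilde h\|_\sharp. \]
Fix a large integer $T\ge2T_0$, independent of $\eta$. By Lemma \ref{inverse},
(\ref{error}) and the contraction principle, there is a solution with
$\|u^\sharp\|_\sharp\le C\eta$. Then also $\|Lu^\sharp\|_\sharp\le C\eta$, and
interpolation on unit intervals bounds $(u^\sharp)'$ in the same way. Therefore
\begin{equation}\label{udecay}
  |u(t)|+|u'(t)|\le C\eta\,t^{-21}.
\end{equation}

\medskip\noindent
{\em Step 4: Smoothness.} Let $y$ belong to $u$, and let $Y$ belong to $u^\flat$
as in Lemma \ref{tail}. We first show that the volume preserving map
\[ W=(\id+y(T,\cdot))\circ(\id+Y)^{-1} \]
is $C^\infty$. Let $q(t,\zeta')$ solve $\dot q=X(t,q,u^\flat)$ with
$q(T_0)=\zeta'$. All derivatives of $X$ grow at most polynomially in $t$, and
$\nabla_\zeta X=O(t^{-17})$ is integrable. By the variational equations, every
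$\zeta'$-derivative of $q$ grows at most polynomially. We have $W=q(T)+d(T)$, where
\[ d(t)=-\int_t^\infty\big[X(t',q+d,u^\flat+u^\sharp)-X(t',q,u^\flat)\big]\,dt'. \]
Gronwall's inequality gives $d=O(\eta t^{-m})$ for every $m$. Differentiate the
equation $k$ times in $\zeta'$. The highest derivative of $d$ has the integrable
coefficient $\nabla_\zeta X$. The remaining terms, taken together, are bounded by a
power of $t$ times $u^\sharp$ and lower derivatives of $d$. By induction, all
derivatives of $d$ are $O(\eta t^{-m})$ for every $m$. To justify the differentiation,
cut off $u^\sharp$ at a large time, after which $d=0$, and pass to the limit using
these uniform bounds. Hence $W$ is smooth, and $W\to\id$ in $C^\infty$ as $\eta\to0$.

Let $F(t)$ be the image of the measure $g\,d\zeta$ under
\[ \zeta\mapsto\big(z(t+s+y_1,\delta+y_2,\ell),\ell\big). \]
At $t=T$ this map is the composition of $\id+Y$, $W$, and a fixed analytic local
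diffeomorphism. By Lemmas \ref{char}(b) and \ref{tail}, the first of these sends
$g\,d\zeta$ to a measure with a $C_0^\infty$ density, which tends to $\eps g_0$ in
$C^\infty$ as $\eta\to0$. So $F(T)$ has a nonnegative $C_0^\infty$ density as well.
By construction $F$ is transported by (\ref{ham}), and (\ref{solved}) is
(\ref{field}). These two equations show inductively that $u$ and $F$ are $C^\infty$.
Lemma \ref{reduction} yields a smooth solution of (\ref{vlasov}), (\ref{maxwell})
for $t\ge T$.

Shifting both $t$ and $x_1$ by $T$ leaves $\xi$ unchanged and makes the initial time
zero. The data then converge as asserted, and (\ref{udecay}) gives the convergence
of the fields in (c). The shift does not affect the remaining claims, and we omit it.

\medskip\noindent
{\em Step 5: Asymptotics.} Let $\gamma^0(t,\zeta)$ be the energy (\ref{orbit}) at
$\tau=t+s$. By Lemmas \ref{analytic} and \ref{char}(a), the true energy of the particle
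with label $\zeta$ is $(1+o(1))\gamma^0$, uniformly in $\zeta$. Thus
\[ {\cal I}_\theta(t)=\int\gamma^\theta F\,dz\,d\ell
   =(1+o(1))\int(\gamma^0)^\theta g\,d\zeta. \]
Labels away from $\delta=0$ contribute a bounded amount. Near $\delta=0$ we have
$g=\eta g_1[u^\flat]\le C\delta^n$, and
$\gamma^0\le C\min\{t^{2/3},\delta^{-2}\}$ by (\ref{sizes}). This proves boundedness
for $2\theta<n+1=2\kappa$.

For $\theta>\kappa$ substitute $\delta=t^{-1/3}\hat\delta$ and
$\sigma=t^{1/3}\hat\sigma$ in (\ref{orbit}). As $t\to\infty$,
\[ t^{-2/3}\gamma^0\to\hat\gamma(\hat\delta)
   =\beta a^2\,\frac{1-\cos\hat\delta\hat\sigma}{\hat\delta^2},\qquad\mbox{where}\quad
   \beta a^2\,\frac{\hat\delta\hat\sigma-\sin\hat\delta\hat\sigma}{\hat\delta^3}=1. \]
The function $\hat\delta^n\min\{1,|\hat\delta|^{-2\theta}\}$ is integrable, so
dominated convergence gives
\[ t^{-\frac23(\theta-\kappa)}\,{\cal I}_\theta(t)\to
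   \int(\delta^{-n}g)\big|_{\delta=0}\,ds\,d\ell\
   \int_\R\hat\gamma(\hat\delta)^\theta\,\hat\delta^n\,d\hat\delta. \]
The limit is positive, by Lemma \ref{tail}(c) and since
$\hat\gamma(0)=(\frac92\beta a^2)^{1/3}$. This proves (a).

The support of $g$ contains labels with $\delta=0$. Hence
$P_\infty(t)\ge(\hat\gamma(0)-o(1))\,t^{2/3}$. Conversely, (\ref{ham}) gives
\begin{equation}\label{zgrowth}
  \Big|\frac d{dt}|z|^3\Big|\le\frac{3\beta|b||z|^2}\gamma,\qquad
  \gamma\ge\max\Big\{1,\frac{|z|^2}{2\beta}-|\ell-u_3|\Big\}.
\end{equation}
As $b\to a$ and $\ell-u_3$ is bounded, it follows that
$|z|^3\le(6\beta^2a+o(1))\,t$ on the support. Since $|p|\le|z|^2/(2\beta)+|z|+C$,
this is the matching upper bound in (b).

Finally, let $\varphi(z,\ell)$ be bounded and continuous. For each label with
$\delta\ne0$, the difference between the true and the unperturbed value of $z$ tends
to zero. The Riemann-Lebesgue lemma in the variable $1/\Pi$ therefore yields
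\[ \int\varphi\,F(t)\,dz\,d\ell\to\int\langle\varphi\rangle\,g\,d\zeta. \]
The right side defines an integrable density $F_\infty$, and $f_\infty$ is obtained
from (\ref{ans2}) with $u=0$. By (\ref{orbit}), an orbit with small $\delta$ has
$\gamma\le C\delta^{-2}$, and it spends a fixed fraction of its period at
$\gamma\ge c\delta^{-2}$. So the mass of $f_\infty$ in $|p|>R$ is comparable to
$\int_{|\delta|<R^{-1/2}}\delta^n\,d\delta$, and hence to $R^{-\kappa}$.
This proves (c). \hfill$\Box$


\section{Proof of Corollary \ref{maincor}}
\label{corproof}

For a helical solution, the energy density
${\cal I}_1+\frac12(|E|^2+|B|^2)$ does not depend on $x$. By conservation of energy
it does not depend on $t$ either.
\medskip

\noindent
(a) We have $\rho\le{\cal I}_1$, and $\sigma_{-1}\le2{\cal I}_1$ because
$1-|v|\ge1/(2\gamma^2)$. It thus suffices to make the $C^k$ norm and the energy of the
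data small. This is achieved by choosing in Theorem \ref{main} first $a$ and $\beta$,
then $\eps$, and then $\eta$ small.
\medskip

\noindent
(b) We may assume that $F\ne0$. The energy bounds $b$, $b'$ and $\int p_1F$.
From (\ref{ham}) and (\ref{field}),
\[ \frac d{dt}\int\frac{|z|^2}{2\beta}\,F\,dz\,d\ell
   =\im\big(\bar b\,(b''-2ib')\big)=\frac d{dt}\big(\im(\bar bb')-|b|^2\big), \]
so $\int|z|^2F$ is bounded too. Integrating $u_3=\ell-p_1+|z|^2/(2\beta)$ against $F$
shows that $u_3$ is bounded. Since $\ell$ is conserved, the right side of the first
inequality in (\ref{zgrowth}) is bounded on the support of $F$. Hence
$|z|^3\le C(1+t)$ there, and $P_\infty(t)\le C(1+t)^{2/3}$. \hfill$\Box$


\end{document}
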